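# Coisotropic submanifolds that cannot be quantized

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a connected coisotropic submanifold of standard symplectic $\mathbb R^{14}$ on which no nonzero vector bundle deforms to a module over any star product. Every symplectic manifold of dimension at least 14 contains a compact coisotropic submanifold whose vanishing ideal does not deform to a left ideal for any star product. We also construct a complex symplectic manifold whose structure sheaf has no deformation quantization. These results follow from a Groenewold–van Hove theorem for finitely presented groups of symplectomorphisms, with arbitrary finite multiplicity.

## 1. Introduction

Let $C$ be a properly embedded coisotropic submanifold of a symplectic manifold $M$, with vanishing ideal $J_C$. In deformation quantization, Dirac's quantization of first class constraints asks for a star product for which $J_C$ deforms to a left ideal. The reduced quantum algebra is then the normalizer of this ideal modulo the ideal. This programme motivates the coisotropic algebras and modules of Dippell, Esposito, Menke and Waldmann [DMW, DEW]. We show that its first step can be impossible.

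A *star product* is an associative product $f\star g=fg+\sum_{i\geq1}\hbar^iC_i(f,g)$ on $C^\infty(M,\mathbb C)[[\hbar]]$ with unit $1$, bidifferential $C_i$, and $[f,g]=\hbar\{f,g\}+O(\hbar^2)$.

**Definition.** A complex vector bundle $E\to C$ is *quantizable* if there exist:

- an open neighbourhood $M_0$ of $C$ and a star product on $M_0$;
- a left module $\mathcal E$ over $A=(C^\infty(M_0)[[\hbar]],\star)$, without $\hbar$-torsion, such that $\mathcal E/\hbar\mathcal E\cong C^\infty(C,E)$ as a $C^\infty(M_0)$-module.

The star product is arbitrary, and the module need not satisfy any continuity, locality or unitarity condition. Suppose $J_C$ deforms to a left ideal $\hat J$, meaning that $\hat J$ reduces to $J_C$ and $\hat J\cap\hbar A=\hbar\hat J$. Then $A/\hat J$ quantizes the trivial line bundle.

### Previous results

Positive results are known for constraint hypersurfaces (Glößner [Gl]) and for regular reduction by proper group actions (Bordemann–Herbig–Waldmann [BHW]). They are also known when the reduced space is a manifold or the Atiyah–Molino class vanishes (Bordemann [Bo]), and when a cohomological anomaly vanishes (Cattaneo–Felder [CF]). Dippell [D] treats the first order problem.

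In the negative direction, Bordemann found a necessary condition at order three, involving the Atiyah–Molino class and the characteristic class of the star product. He remarked that he did not see how the latter could compensate the former in general. Baranovsky [Ba] and Baranovsky–Huey [BH] give obstructions for bundles over a fixed quantization.

Willwacher [W] gave a counterexample in a degenerate Poisson manifold. There $C$ is a zero of the Poisson tensor, and the star products considered come from formal Poisson structures vanishing at that point. He left open whether the anomaly is removable in general. I know of no earlier example, in a symplectic manifold, that excludes all star products.

Every complex symplectic manifold $X$ is quantized by an algebroid stack (Kontsevich [K], Polesello–Schapira [PS]). A quantization by a *sheaf of algebras* is known to exist when $H^2(X,\mathbb C)\to H^2(X,\mathcal O_X)$ is surjective; see Nest–Tsygan [NT], Bezrukavnikov–Kaledin [BK] and Leung–Yau–Ye [LYY]. A Rozansky–Witten class constrains the possible characteristic classes [BGNT]. I know of no earlier example admitting no such sheaf.

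### New results

**Theorem A.**

1. Standard symplectic $\mathbb R^{14}$ contains a connected, properly embedded coisotropic submanifold of codimension 5 on which no nonzero vector bundle is quantizable.
2. For every $r\geq1$, every symplectic manifold of dimension at least 14 contains a compact connected coisotropic submanifold, without boundary, on which no vector bundle of rank between $1$ and $r$ is quantizable.

For these submanifolds $J_C$ deforms to a left ideal for no star product. The same holds for right ideals, by passing to the opposite product and replacing $\hbar$ by $-\hbar$.

**Theorem B.** There is a connected complex symplectic manifold of complex dimension 16 whose structure sheaf has no deformation quantization as a sheaf of algebras.

The method also answers the lifting problems for group actions [F, dK] and for Poisson maps [Bo] in the negative, even when the star products may be chosen freely.

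**Theorem C.**

1. Every symplectic manifold of dimension at least 4 carries a finitely generated group of compactly supported Hamiltonian diffeomorphisms whose action lifts to $\mathbb C[[\hbar]]$-algebra automorphisms of no star product.
2. There is a Poisson submersion $\phi$ between compact symplectic manifolds, of dimensions 8 and 4, such that for no pair of star products does $\phi^*$ deform to a homomorphism given by differential operators.

Section 2 constructs group actions that do not lift to matrices over the formal Weyl algebra. Section 3 shows that a quantized bundle on $C$ would produce such a lift of the holonomy of each characteristic leaf. Sections 4 and 5 contain the geometric constructions.

The ultimate source of the obstruction is Groenewold's failure of the bracket relation for cubic polynomials [Go]. The classical finite multiplicity version of his theorem [AM, §5.4] uses self-adjointness, which is not available here. Lemma 2.3 is in the spirit of the finite order theorem for natural bundles of Epstein and Thurston [ET].

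## 2. A Groenewold–van Hove theorem for groups

Fix $n\geq2$ and linear Darboux coordinates $(x,p,w,\xi,z)$ on $\mathbb R^{2n}$, where $\{x,p\}=\{w,\xi\}=1$ and $z\in\mathbb R^{2n-4}$. For an algebraically closed field $K\supseteq\mathbb C$, put

$$O=K[[x,p,w,\xi,z]],\qquad W=(O[[\hbar]],\text{Moyal product}),\qquad B=\operatorname{Mat}_r(W).$$

Give the coordinates degree 1 and $\hbar$ degree 2. Let $F^N\subset B$ be the ideal of elements of degree at least $N$. Since $\hbar=[x,p]$, this is the $N$-th power of the Jacobson radical. Every $K[[\hbar]]$-algebra automorphism of $B$ therefore acts on the finite-dimensional algebras $B/F^N$. It also acts on the centre $O$ of $B/\hbar B$.

Every star product is locally equivalent to the Moyal product. By Hadamard's lemma, its completion at the ideal of elements whose classical part vanishes at a given point is $W$, with $K=\mathbb C$. The same holds for germs, and for holomorphic functions on a convex domain.

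A germ $g$ fixing $0$ acts on $O$ by $f\mapsto f\circ g^{-1}$. Let $\rho$ be a homomorphism from a group $\Gamma$ to symplectomorphisms, or symplectic germs, fixing $0$. A *rank $r$ lift* of $\rho$ over $K$ is a homomorphism $\Gamma\to\operatorname{Aut}_{K[[\hbar]]}B$ inducing this action on $O$.

Let $\mathcal G$ be the group of real-analytic symplectic germs of $(\mathbb R^4,0)$, in the variables $(x,p,w,\xi)$. Fix an open ball $\Delta\subset\mathbb R^{2n}$ centred at $0$. Let $G$ be the group of compactly supported Hamiltonian diffeomorphisms of $\Delta$ whose germ at $0$ is $g\times\mathrm{id}_z$ for some $g\in\mathcal G$.

**Theorem 2.1.** Suppose $n=2$ or $r=1$. There are a finitely presented group $\Gamma$ and a homomorphism $\rho:\Gamma\to G$ with no rank $r$ lift over $\mathbb C$.

### 2.1. Differentiating abstract representations

Write $y=(x,p)$. If $f$ is a real polynomial with a critical point at $0$, let $e^f\in\mathcal G$ be the Hamiltonian flow map that acts on functions by $\exp\{f,\cdot\}$. For $j\geq2$, let $\mathcal H_j\subset\mathcal G$ be the subgroup of germs of the form

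$$(y,w,\xi)\longmapsto\bigl(y+w^ja(y,w),\ w,\ \xi+w^{j-1}b(y,w)\bigr).$$

It contains $e^{w^jf}$ for each $f\in\mathbb R[x,p]$, and it commutes with $e^{w^2}$. Put $D(y,w,\xi)=(y,w/2,2\xi)$ and $\delta h=D^{-1}hD$.

**Lemma 2.2.** For $h\in\mathcal H_j$ and an integer $1\leq m\leq2^{j-1}$, there is $u\in\mathcal H_j$ with $u=h(\delta u)^m$.

*Proof.* In terms of $v=(y,w\xi)$, the germ $h$ is a family of maps $h_w(v)=v+w^jc(y,w)$, and $(\delta h)_w=h_{w/2}$. Complexify, and choose $\epsilon,\kappa>0$ so that $c$ and $\partial_yc$ are bounded by $\kappa$ for $|y|<2\epsilon$, $|w|<\epsilon$.

Set $u_0=\mathrm{id}$ and $u_{i+1}=h(\delta u_i)^m$. Then $(u_i)_w$ is a word containing $m^s$ copies of $h_{2^{-s}w}$ for each $s<i$. We have

$$\sum_{s\geq0}m^s|2^{-s}w|^j\leq2|w|^j.$$

So for $|y|<\epsilon$ and $w$ in a fixed small disc, all subwords are defined. Their Lipschitz constants are at most $\exp(2\kappa|w|^j)$.

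The word $(u_{i+1})_w$ is obtained from $(u_i)_w$ by inserting $m^i$ copies of $h_{2^{-i}w}$. The two maps therefore differ by $O(2^{-i}|w|^j)$, uniformly in $i$. Hence $w^{-j}((u_i)_w-\mathrm{id})$ converges uniformly. The limit defines a real-analytic symplectic germ $u\in\mathcal H_j$ solving the equation. ∎

Let $P_k\subset K[x,p]$ be the space of homogeneous polynomials of degree $k$, and let

$$\mathfrak s=P_2\oplus\langle w^2,w\xi,\xi^2\rangle\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2.$$

A vector in an $\mathfrak s$-module has *weight* $j$ if $w\xi$ acts on it by $-j$. Thus $w^j$ has weight $j$.

**Lemma 2.3.** Let $\sigma:\mathcal G\to\mathbf H$ be an abstract homomorphism to a linear algebraic group over $K$. It determines a Lie algebra homomorphism $q:\mathfrak s\to\operatorname{Lie}\mathbf H$ and linear maps $Q_2,Q_4:K[x,p]\to\operatorname{Lie}\mathbf H$ such that, for $j=2,4$ and $\eta\in P_2$,

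$$
\begin{gathered}
[q(w\xi),Q_jf]=-jQ_jf,\qquad [q(w^2),Q_jf]=0,\\
[q(\eta),Q_jf]=Q_j\{\eta,f\},\qquad [Q_2f,Q_2g]=Q_4\{f,g\}.
\end{gathered}\tag{1}
$$

The construction is natural in $\mathbf H$. For the action of $\mathcal G$ on finite jets of functions, it gives $q(\eta)=\{\eta,\cdot\}$ and $Q_jf=\{w^jf,\cdot\}$.

*Proof.* Embed $\mathbf H$ in $GL(V)$, with $d=\dim V$.

We first recall the standard proof that a representation of $SL_2(\mathbb Q)$ on $V$ is algebraic. Let $u_\pm(t)$ be the elementary matrices. Each is conjugate to its fourth power, so the eigenvalues of its image have order dividing $\ell=4^{d!}-1$. Since $u_\pm(t)=u_\pm(t/\ell)^\ell$, the image is unipotent. Its logarithm is additive in $t$, so the image is polynomial in $t$. For $c\neq0$,

$$\begin{pmatrix}a&b\\c&e\end{pmatrix}=u_+\Bigl(\frac{a-1}{c}\Bigr)u_-(c)\,u_+\Bigl(\frac{e-1}{c}\Bigr).$$

Thus the representation is regular on $\{c\neq0\}$, and by translation it is regular everywhere.

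Consequently $\sigma$ is algebraic on $SL_2(\mathbb Q)\times SL_2(\mathbb Q)\subset\mathcal G$. Let $q$ be its differential, and grade $\mathsf E=\operatorname{End}V$ by weight. Conjugation by $\sigma(D^{-1})$ multiplies $\mathsf E_i$ by $2^{-i}$. We claim that

$$\sigma(\mathcal H_j)\subset1+\mathsf E_{\geq j}.\tag{2}$$

The group $\sigma(\mathcal H_j)$ commutes with $\sigma(e^{w^2})$, hence with the raising operator $q(w^2)$. By $\mathfrak{sl}_2$-theory it lies in $\mathsf E_{\geq0}$. On this algebra, taking the weight zero part is multiplicative and invariant under $\delta$. By Lemma 2.2 every $h\in\mathcal H_j$ is $u(\delta u)^{-1}$ with $u\in\mathcal H_j$. So $\sigma(h)\in1+\mathsf E_{\geq1}$.

Now suppose $\sigma(\mathcal H_j)\subset1+\mathsf E_{\geq i}$, where $1\leq i<j$. Write $h=u(\delta u)^{-2^i}$. The weight $i$ parts of $\sigma(u)$ and $\sigma(\delta u)^{2^i}$ agree, so that of $\sigma(h)$ vanishes. This proves (2) by induction.

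For $f\in\mathbb Q[x,p]$, let $Q_jf$ be the weight $j$ part of $\sigma(e^{w^jf})$. This is also the weight $j$ part of its logarithm. It therefore lies in $\operatorname{Lie}\mathbf H$ and is natural in $\mathbf H$. The Campbell–Hausdorff formula gives

$$e^{w^jf}e^{w^jg}\in e^{w^j(f+g)}\mathcal H_{j+1},\qquad
e^{w^2f}e^{w^2g}e^{-w^2f}e^{-w^2g}\in e^{w^4\{f,g\}}\mathcal H_5.$$

By (2), $Q_j$ is additive and the last identity in (1) holds. Also, $Q_jf$ commutes with $q(w^2)$, and $Q_j$ is equivariant for the first copy of $SL_2(\mathbb Q)$. Extend $Q_j$ linearly over $K$ and differentiate the equivariance to obtain (1). The assertion about jets follows from the definition. ∎

### 2.2. The infinitesimal obstruction

**Lemma 2.4.** Let $\nu\geq0$ be an integer and put $k=12\nu+4$. Let $\Xi$ be a finite $K[[\hbar]]$-linear combination of Moyal commutators $[x^ap^b,x^cp^d]$ with

$$b,c\leq\nu,\qquad k-\nu\leq a\leq k+2\nu.$$

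If $\Xi=\gamma(xp)^{k-1}$ with $\gamma\in K[[\hbar]]$, then $\gamma=0$.

*Proof.* With the convention $1/i!=0$ for $i<0$, Moyal's formula reads

$$[x^ap^b,x^cp^d]=2\sum_{s+t\text{ odd}}
\frac{(-1)^t(\hbar/2)^{s+t}\,a!\,b!\,c!\,d!\;x^{a+c-s-t}p^{b+d-s-t}}{s!\,t!\,(a-s)!\,(d-s)!\,(b-t)!\,(c-t)!}.$$

Put $m_0=k+3\nu$, and consider the coefficient of $(xp)^m$ for odd $m$ with $1\leq m\leq m_0$. Only commutators with $a+c=b+d$ even contribute. For each $t\leq\min(b,c)$ we have $s=m_0-m-e$, where

$$e=m_0-(a+c-t)\in[0,4\nu].$$

Up to a factor in $K[[\hbar]]$ independent of $m$, the corresponding term is

$$\frac{(2/\hbar)^m}{(m_0-m-e)!\,(m-(c-t))!\,(m-(b-t))!}.$$

For integers $i,e\geq0$ we have $1/(i-e)!=i(i-1)\cdots(i-e+1)/i!$. The coefficient of $(xp)^m$ in $\Xi$ is therefore

$$\frac{(2/\hbar)^m\,\Pi(m)}{(m_0-m)!\,(m!)^2},$$

where $\Pi$ is a polynomial over $K((\hbar))$ of degree at most $6\nu$. By hypothesis, $\Pi$ vanishes at the $6\nu+1$ integers $1,3,\dots,k-3$. Hence $\Pi=0$. Taking $m=k-1$ gives $\gamma=0$. ∎

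**Proposition 2.5.** Suppose $n=2$ or $r=1$. There are no $q,Q_2,Q_4$ as in (1), with values in the continuous $K[[\hbar]]$-linear derivations of $B$, such that $q(\eta)$ and $Q_jf$ induce $\{\eta,\cdot\}$ and $\{w^jf,\cdot\}$ on $O$.

*Proof.* Suppose they exist. Every such derivation is $\hbar^{-1}\operatorname{ad}a$, where $a\in B$ is a scalar matrix modulo $\hbar$ and is unique up to $K[[\hbar]]$; see, for example, [Ba, §3.3].

*Normalization.* For quadratic $\eta$ we have $\hbar^{-1}\operatorname{ad}\eta=\{\eta,\cdot\}$. So

$$q(\eta)=\{\eta,\cdot\}+\operatorname{ad}b(\eta),\qquad b(\eta)\in B/K[[\hbar]].$$

The degree zero part of $b$ is a representation $\lambda:\mathfrak s\to\mathfrak{sl}_r$. The lowest positive degree part of $b$ is a 1-cocycle of $\mathfrak s$ in a finite-dimensional module. By Whitehead's lemma, it can be removed by conjugating with $\exp(\operatorname{ad}c)$ for some $c\in B$ of that degree. These successive conjugations converge and act trivially on $O$. We may thus assume that $\mathfrak s$ acts on $B$ by

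$$\eta\cdot a=\{\eta,a\}+[\lambda(\eta),a].$$

The constants $K[[\hbar]]$ have weight zero. So $Q_jf$ has a unique representative in $B$ of weight $j$, which we again denote by $Q_jf$. Each identity in (1) has nonzero weight, and therefore holds for these representatives. Explicitly, for $\eta\in P_2$,

$$
\begin{gathered}
Q_jf\equiv w^jf\pmod\hbar,\qquad w^2\cdot Q_jf=0,\\
\eta\cdot Q_jf=Q_j\{\eta,f\},\qquad [Q_2f,Q_2g]=\hbar Q_4\{f,g\}.
\end{gathered}\tag{3}
$$

*The case $r=1$.* Here $\lambda=0$, so $Q_jf$ is $w^j$ times a series in $x,p,z,\hbar$. By Schur's lemma, $Q_2f=cw^2f$ on $P_3$ and $Q_4f=c'w^4f$ on $P_4$, where $c,c'\in K[[z,\hbar]]$ and $c\equiv1\pmod\hbar$. The last identity in (3), applied to $x^3,p^3$, becomes

$$(c\star c)\bigl(9\hbar x^2p^2+\tfrac32\hbar^3\bigr)=9\hbar c'x^2p^2.$$

Setting $x=p=0$ gives a contradiction.

*The case $n=2$.* Put $\nu=2r-2$. Suppose $a\in B$ has weight $j$ and $w^2\cdot a=0$. Then every monomial $w^s\xi^t$ occurring in $a$ satisfies

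$$t\leq\nu,\qquad |s-t-j|\leq\nu.\tag{4}$$

Indeed, $2w\partial_\xi a=-[\lambda(w^2),a]$ and $(\operatorname{ad}\lambda(w^2))^{\nu+1}=0$, which gives the first bound. The second holds because $\operatorname{ad}\lambda(w\xi)$ is diagonalizable with integer eigenvalues in $[-\nu,\nu]$. The same argument applies to the pairs $(x,p)$ and $(p,x)$.

Let $R$ be the commutant of $T=w^2+\hbar\lambda(w^2)$ in the Moyal algebra $\operatorname{Mat}_r(K[[\hbar]][w,\xi])$. By (3) and (4), each $Q_jf$ lies in $R[[x,p]]$.

The Moyal algebra acts on $V=K[[\hbar]][w]^r$, with $\xi=-\hbar\partial_w$. Since $T-1$ is monic of degree two in $w$, the quotient $V/(T-1)V$ is free of rank $2r$ over $K[[\hbar]]$. The algebra $R$ acts on this quotient. Let $\tau:R\to K[[\hbar]]$ be the resulting trace, and extend it coefficientwise to $R[[x,p]]$.

Take $k=12\nu+4$. Since $\lambda(P_2)\subset R$, the map $\tau Q_4$ is equivariant for $P_2\cong\mathfrak{sl}_2$. By Schur's lemma it is multiplication by some $\gamma\in K[[\hbar]]$ on $P_{2k-2}$. Modulo $\hbar$, the element $w^4$ acts as the identity on $V/(T-1)V$. Hence $\gamma\equiv2r\pmod\hbar$. Now (3) gives

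$$\tau[Q_2x^k,Q_2p^k]=\hbar k^2\gamma(xp)^{k-1}\neq0.$$

Write $Q_2x^k=\sum\alpha_{ab}x^ap^b$ and $Q_2p^k=\sum\beta_{cd}x^cp^d$, with coefficients in $R$. By (4) these sums are finite, with $b,c\leq\nu$ and $k-\nu\leq a\leq k+2\nu$. Since $\tau$ is a trace,

$$\tau[Q_2x^k,Q_2p^k]=\sum\tau(\alpha_{ab}\beta_{cd})\,[x^ap^b,x^cp^d].$$

This contradicts Lemma 2.4. ∎

### 2.3. Proof of Theorem 2.1

We first show that $G$ itself has no rank $r$ lift over any $K$. Suppose $\sigma$ is one, and let $\sigma_N$ be the induced representation on $B/F^N$.

*Step 1: passage to germs.* Let $G_\epsilon\subset G$ consist of the elements supported in the open ball of radius $\epsilon$. Let $G^\circ_\epsilon\subset G_\epsilon$ consist of those equal to the identity near $0$. Every symplectic germ is joined to the identity by a path of symplectic germs: rescale it to its linear part and use the connectedness of $Sp_{2n}(\mathbb R)$. Cutting off the generating Hamiltonian shows that $G_\epsilon/G_\epsilon^\circ=\mathcal G$.

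For fixed $N$, the group $\sigma_N(G^\circ_\epsilon)$ is abelian when $\epsilon$ is small. Otherwise we could choose infinitely many pairs $a_i,b_i$ with noncommuting images, each pair supported in a ball on which all earlier pairs are the identity. Elements of different pairs commute. Taking the commutator of a relation $\sum c_i\sigma_N(a_i)=0$ with $\sigma_N(b_j)$ gives $c_j=0$. The $\sigma_N(a_i)$ would then be linearly independent, which is impossible in finite dimensions.

For such $\epsilon$, the group $\sigma_N(G^\circ_\epsilon)$ is central in $\sigma_N(G_\epsilon)$. Indeed, let $h\in G^\circ_\epsilon$ and $g\in G_\epsilon$. Write $g=g'g''$, where $g'$ is supported in a ball on which $h$ is the identity and $g''\in G^\circ_\epsilon$. The images of both factors commute with $\sigma_N(h)$.

The Zariski closures of $\sigma_N(G_\epsilon)$ stabilize as $\epsilon\to0$, to an algebraic group $\mathbf H_N$ of automorphisms of $B/F^N$. The maps $\mathbf H_{N+1}\to\mathbf H_N$ are surjective. We obtain compatible homomorphisms

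$$\mathcal G\longrightarrow\mathbf H_N/Z(\mathbf H_N).$$

*Step 2: differentiation.* Apply Lemma 2.3 to these homomorphisms. The map $\operatorname{Lie}\mathbf H_N\to\operatorname{Lie}(\mathbf H_N/Z(\mathbf H_N))$ is a central extension. Since $\mathfrak s$ is semisimple, $q$ lifts uniquely. The extension is bijective on each space of nonzero weight. Hence $Q_2,Q_4$ also lift uniquely with their weights, and (1) still holds.

By naturality and uniqueness, these lifts are compatible as $N$ varies. For the same reason they induce $\{\eta,\cdot\}$ and $\{w^jf,\cdot\}$ on jets of functions. Their inverse limit contradicts Proposition 2.5.

*Step 3: finite presentation.* For a finite subset $S\subset G$, let $\Gamma_S$ have generators $[g]$ for $g\in S$, and relations $[g][h]=[gh]$ whenever $g,h,gh\in S$. Suppose that each natural homomorphism $\Gamma_S\to G$ has a rank $r$ lift $\sigma_S$ over $\mathbb C$.

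Choose an ultrafilter on the finite subsets of $G$ containing every set $\{S:S\supseteq S_0\}$. Let $K$ be the corresponding ultrapower of $\mathbb C$, which is algebraically closed. For fixed $g$ and $N$, the matrices of $\sigma_S([g])$ on $B/F^N$ define a matrix over $K$. These matrices are algebra automorphisms fixing $\hbar$. They are compatible in $N$, multiplicative in $g$, and induce the given action on $O$.

They form a rank $r$ lift of $G$ over $K$, which we have excluded. So some $\Gamma_S\to G$ has no rank $r$ lift. ∎

## 3. A quantized bundle lifts the holonomy

The characteristic foliation of a coisotropic submanifold is transversely symplectic. In transverse Darboux coordinates, the holonomy of a leaf is a homomorphism from its fundamental group to symplectic germs fixing $0$.

**Proposition 3.1.** If $C$ carries a quantizable bundle $E$ of rank $r\geq1$, then the holonomy of every characteristic leaf has a rank $r$ lift over $\mathbb C$.

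*Proof.* Let $A$ and $\mathcal E$ be as in the definition, and let $\mathcal A$ be the sheaf of star product algebras on $M_0$.

*Localization.* Put $A_i=A/\hbar^iA$. A stalk of $\mathcal A/\hbar^i$ is $A_i/I$, where $I$ consists of the elements vanishing near the point. For each $a\in I$ there is a cutoff function $\chi\in I$ with $\chi\star a=a\star\chi=a$. Hence $A_i/I$ is flat over $A_i$. The sheaves

$$\mathcal F_i=(\mathcal A/\hbar^i)\otimes_{A_i}\mathcal E/\hbar^i\mathcal E$$

therefore fit into exact sequences $0\to\underline E\xrightarrow{\hbar^i}\mathcal F_{i+1}\to\mathcal F_i\to0$, where $\underline E$ is the sheaf of smooth sections of $E$. This sheaf is acyclic on every open set. It follows that $\mathcal F=\varprojlim\mathcal F_i$ has, over each open set, an $\hbar$-adically complete and torsion-free module of sections that reduces to the sections of $E$.

*Local form.* Choose a Darboux cube with coordinates $(t_i,\pi_i,v)$, where $\{t_i,\pi_j\}=\delta_{ij}$, $C=\{\pi=0\}$, and $v$ denotes the transverse coordinates. Identify the star product on this cube with the Moyal product.

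The operators $\nabla_i=-\hbar^{-1}\pi_i$ are defined on $\mathcal F$ and commute. They satisfy

$$\nabla_i(fs)=f\nabla_is+(\partial_{t_i}f)s.$$

Modulo $\hbar$, they form a flat connection on $E$ along the leaves. Choose a parallel frame on the cube. The Poincaré lemma with parameters lifts it, order by order, to sections $e_1,\dots,e_r$ of $\mathcal F$ killed by all the $\pi_i$.

Let $\mathcal A_0\subset\mathcal A$ be the subalgebra of series independent of $\pi$. Let $\mathcal W\subset\mathcal A_0$ be the subalgebra of series depending only on $v$. Along $C$, the $e_a$ form an $\mathcal A_0$-basis of $\mathcal F$, because they do so modulo $\hbar$. The sections killed by all $\pi_i$ are then exactly $\bigoplus_a\mathcal We_a$. So an $\mathcal A$-linear endomorphism of $\mathcal F$ is given by a matrix over $\mathcal W$.

Conversely, every such matrix defines an $\mathcal A$-linear endomorphism. To see this, apply Hadamard's lemma order by order to write $f\star a=a'+\sum_i g_i\star\pi_i$, for $f\in\mathcal A$ and $a\in\mathcal A_0$, with $a'\in\mathcal A_0$. Then $f(ae)=a'e$ for every section $e$ killed by the $\pi_i$.

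*Monodromy.* We have shown that the globally defined sheaf $\mathcal B=\mathcal End_{\mathcal A}(\mathcal F)^{\mathrm{op}}$ on $C$ is locally $\operatorname{Mat}_r(\mathcal W)$. Its restriction to a leaf is thus a locally constant sheaf of algebras, whose completed stalks are isomorphic to $B$.

Through its action on $E$, the centre of $\mathcal B/\hbar\mathcal B$ is canonically the sheaf of functions constant along the leaves. The monodromy of that sheaf is the holonomy. The monodromy on the completed stalk of $\mathcal B$ is the required lift. ∎

## 4. Proofs of Theorems A and C

Take $n=2$ and let $\Delta\subset\mathbb R^4$ be the open unit ball. It embeds symplectically in $\mathbb{CP}^2=S^5/S^1$, and the Hopf fibration $\mathrm{pr}:S^5\to\mathbb{CP}^2$ is trivial over it.

**Proposition 4.1.** Let $L\subset\mathbb R^5$ be a connected, properly embedded hypersurface without boundary, and let $\rho:\pi_1L\to G$ be a homomorphism. There is a properly embedded coisotropic submanifold $C\cong L\times S^5$ of $\mathbb R^{14}$ with a characteristic leaf $L\times S^1$ whose holonomy restricts to $\rho$ on $\pi_1L$.

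*Proof.* The group $\operatorname{Symp}_c(\Delta)$ is weakly contractible by Gromov's theorem [Gr]. The principal bundle over $L$ defined by $\rho$ therefore has a smooth section. Equivalently, there is a smooth family $\Phi:\widetilde L\to\operatorname{Symp}_c(\Delta)$, with locally uniformly compact supports, such that $\Phi(\gamma l)=\rho(\gamma)\Phi(l)$.

Define $\Psi:\widetilde L\times\Delta\to\Delta$ by $\Psi(l,v)=\Phi(l)v$. The closed form $\Psi^*\omega$ has rank four and descends to $L\times\Delta$. Its kernel foliation has a leaf $\{\Psi=0\}/\pi_1L\cong L$, with holonomy $\rho$.

Let $\vartheta$ be a primitive of $\omega$ on $\Delta$. On each fibre $\{l\}\times\Delta$, the form $\Psi^*\vartheta-\vartheta$ is closed and compactly supported. It is thus the differential of a unique compactly supported function $S(l,\cdot)$. Put

$$\alpha=\Psi^*\vartheta-\vartheta-dS.$$

Then $d\alpha=\Psi^*\omega-\omega$. Moreover, $\alpha$ vanishes on vectors tangent to $\Delta$, and it vanishes near $\widetilde L\times\partial\Delta$. These properties determine $\alpha$, since a closed 1-form vanishing on vectors tangent to $\Delta$ is independent of $v$. So $\alpha$ descends to $L\times\Delta$, and it extends by zero to $L\times\mathbb{CP}^2$.

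Regard $\alpha(l,v)$ as an element of $T_l^*L$, and set

$$C=\{(\alpha(l,\mathrm{pr}(\zeta)),\zeta):l\in L,\ \zeta\in S^5\}\subset T^*L\times\mathbb C^3.$$

Give $T^*L$ the differential of its tautological form. The symplectic form restricts on $C$ to the pullback of $d\alpha+\omega$, which has rank four. Its kernel has dimension $9-4=5$, equal to the codimension of $C$. Hence $C$ is coisotropic. The preimage of the leaf found above is $L\times S^1$, with the stated holonomy.

Finally, $L$ has trivial normal bundle in $\mathbb R^7$. Choose a tubular embedding $\iota:L\times\mathbb R^3\to\mathbb R^7$ with $|\iota(l,s)-l|\leq1$. Its cotangent lift is an open symplectic embedding

$$T^*L\times\mathbb C^3=T^*(L\times\mathbb R^3)\hookrightarrow\mathbb R^{14}.$$

Its restriction to $C$ is proper, because $C\to L$ and $L\to\mathbb R^7$ are proper. ∎

Every finitely presented group is the fundamental group of a compact connected hypersurface in $\mathbb R^5$. For this standard fact, embed a finite presentation 2-complex and take the boundary of a smooth regular neighbourhood.

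**Proof of Theorem A.** For each $s\geq1$, Theorem 2.1 gives $\rho_s:\Gamma_s\to G$ with no rank $s$ lift. Choose a compact connected hypersurface $L_s\subset\mathbb R^5$ with fundamental group $\Gamma_s$.

For part 1, place the $L_s$ far apart along a ray and join consecutive ones by thin tubes. This gives a connected, properly embedded hypersurface with fundamental group $\Gamma_1*\Gamma_2*\cdots$. The homomorphism $\rho_1*\rho_2*\cdots$ has no lift of any rank. Apply Propositions 4.1 and 3.1.

For part 2, use $L_1\#\cdots\#L_r$ to obtain a compact example in $\mathbb R^{14}$. Its product with $(S^1)^i\subset\mathbb R^{2i}$ is coisotropic and retains the obstructing holonomy. A dilation moves this product into any prescribed Darboux ball. Dilations preserve quantizability, since one can rescale $\hbar$. ∎

**Proof of Theorem C.** For part 1, apply Theorem 2.1 with $r=1$ in a Darboux ball, and take the group $\rho(\Gamma)$. A lift to a star product algebra would act on its completion at the centre of the ball. This would be a rank one lift of $\rho$.

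For part 2, take $\rho:\Gamma\to G$ from Theorem 2.1 with $n=2$ and $r=1$, and extend the action by the identity to $\mathbb{CP}^2$. By Gompf's theorem [Gm], $\Gamma$ is the fundamental group of a compact symplectic 4-manifold $M'$. The product symplectic form descends to

$$M=(\widetilde{M'}\times\mathbb{CP}^2)/\Gamma,$$

and the projection $\phi:M\to M'$ is Poisson. Its graph is coisotropic in $M\times\overline{M'}$. The characteristic leaves of the graph are the images of the sets $\widetilde{M'}\times\{v\}$, and the leaf with $v=0$ has holonomy $\rho$.

Suppose $\phi^*$ deforms to a differential homomorphism $\hat\phi$ from $\star'$ to $\star$. As in [Bo], the formula $(f\otimes g)s=f\star s\star\hat\phi(g)$ makes $C^\infty(M)[[\hbar]]$ a module for the star product $\star\otimes\star'^{\mathrm{op}}$ on $M\times\overline{M'}$. The formula extends to all smooth functions on the product because it is given by differential operators. This quantizes the trivial line bundle on the graph, contrary to Proposition 3.1. ∎

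## 5. Proof of Theorem B

A *sheaf quantization* of a complex symplectic manifold $X$ is a sheaf $\mathcal A$ of $\mathbb C[[\hbar]]$-algebras with $\mathcal A/\hbar\mathcal A=\mathcal O_X$, locally given by a holomorphic star product for the symplectic bracket. In Darboux coordinates it is locally isomorphic to the Moyal sheaf, by an isomorphism equal to the identity modulo $\hbar$.

The idea is to use a family of disjoint 5-spheres spanning complex 3-balls with a common centre. Hartogs extension to that centre produces a local system of Weyl algebras.

*Construction.* Take $\rho:\Gamma\to G$ from Theorem 2.1 with $n=8$ and $r=1$. Complexify the germs of $\rho$. They have the form $g_\gamma\times\mathrm{id}$ on $\mathbb C^4\times\mathbb C^{12}$.

Choose a compact connected $L\subset\mathbb R^5\subset\mathbb C^3$ with $\pi_1L=\Gamma$. For $l=(l_1,l_2,l_3)\in L$, put

$$\Sigma_l=\{(\zeta,l_1\zeta,l_2\zeta,l_3\zeta):\zeta\in\mathbb C^3,\ |\zeta|=1\}\subset\mathbb C^{12}.$$

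These spheres form an embedded copy of $L\times S^5$. An open tubular neighbourhood $Y\subset\mathbb C^{12}$ has fundamental group $\Gamma$.

Let $X$ be the suspension of the germs $g_\gamma$ over $Y$. That is, cover $Y$ by simply connected open sets $Y_i$, glue neighbourhoods of the zero sections of $\mathbb C^4\times Y_i$ by the germs $g_\gamma\times\mathrm{id}$, and shrink to a connected Hausdorff neighbourhood of $Y$. Then $X$ is complex symplectic of dimension 16. It has a single-valued coordinate $z\in\mathbb C^{12}$ and, near $Y$, a multivalued coordinate $v\in\mathbb C^4$ with monodromy $g_\gamma$.

Suppose that $\mathcal A$ is a sheaf quantization of $X$.

*Triviality near each sphere.* Since $\Sigma_l$ is simply connected, a branch of $(v,z)$ identifies a neighbourhood of it with an open subset of $\mathbb C^{16}$. There $\Sigma_l$ has a basis of neighbourhoods $U=U'\times U''$, where $U'$ is a spherical shell in the complex 3-plane spanned by $\Sigma_l$ and $U''$ is a polydisc in a linear complement.

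We have $H^2(U,\mathbb C)=0$. We also have $H^1(U,\mathcal O)=0$, by the classical vanishing theorem for shells in $\mathbb C^3$ [AG] and the Künneth formula. Therefore $H^1(U,\mathcal O/\mathbb C)=0$.

Choose Moyal trivializations of $\mathcal A$ on a cover of $U$ by small balls. The first nontrivial term of the transition maps, say at order $\hbar^i$, is a Čech cocycle of symplectic vector fields. These form the sheaf $\mathcal O/\mathbb C$, so the cocycle is a coboundary. We remove it by changing each trivialization by an automorphism $\exp(\hbar^{i-1}\operatorname{ad}f)$. The process converges $\hbar$-adically. Thus $\mathcal A|_U$ is isomorphic to the Moyal sheaf, compatibly with reduction modulo $\hbar$.

*The local system.* By Hartogs' theorem, holomorphic functions on $U$ extend uniquely to its convex hull $\widehat U$, which contains the origin. So $\mathcal A(U)$ is isomorphic to the Moyal algebra $\mathcal O(\widehat U)[[\hbar]]$.

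Let $\mathcal A(\Sigma_l)$ be the ring of germs of sections along $\Sigma_l$. Let $\mathfrak M_l$ be the preimage of the ideal of $\mathcal O(\Sigma_l)$ generated by the coordinates $v,z$. This ideal does not depend on the branch of $v$, because each $g_\gamma$ fixes the origin. Denote the $\mathfrak M_l$-adic completion by $W_l$. A trivialization on $U$, followed by Hartogs extension and Taylor expansion at the origin, identifies $W_l$ with $W$.

For $l'$ near $l$, we have $\Sigma_{l'}\subset U$, and the ball spanned by $\Sigma_{l'}$ lies in the convex set $\widehat U$. A section over $U$ therefore gives the same Taylor series whichever of these spheres is used. Consequently, for each $N$, the algebras $W_l/\mathfrak M_l^N$ form a local system on $L$. Its parallel sections are those that come locally from a single section of $\mathcal A$.

These local systems are compatible in $N$, so their monodromy is a homomorphism $\Gamma\to\operatorname{Aut}_{\mathbb C[[\hbar]]}W$. Modulo $\hbar$, it is analytic continuation of the coordinates $(v,z)$, which is the action of $\rho$. We have obtained a rank one lift of $\rho$, a contradiction. ∎

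## 6. What remains open

The proofs use finitely presented groups obtained by compactness, and I have not tried to minimize dimensions. They do not decide whether a single *compact* coisotropic submanifold can obstruct all ranks, or whether examples exist in codimensions two to four. The manifold of Theorem B is noncompact and is constructed analytically. The corresponding questions for compact complex manifolds and for algebraic varieties are not settled here.
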